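\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{introthm}{Theorem}
\newtheorem{introproblem}[introthm]{Problem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}[proposition]{Definition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
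\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fq}{\mathfrak{q}}

\title{The inverse Galois problem for reductive pro-$p$ groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We refine the Scholz--Reichardt theorem and apply Hensel's lemma to determine, for odd $p$ and under a mild condition on torsion, which $p$-adic analytic pro-$p$ groups with reductive Lie algebra are Galois groups over $\Q$. Each one that occurs does so with finite ramification.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper is about the following $p$-adic form of the inverse Galois problem:
\begin{introproblem}\label{problem}
Let $G$ be a compact $p$-adic Lie group. Is there a Galois extension of $\Q$, ramified at only finitely many primes, whose Galois group is isomorphic to $G$?
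\end{introproblem}
(Our conventions are collected in \S\ref{subsec_notation}.) Since this contains the classical problem, it is natural to restrict the finite quotients of $G$. We take $G$ to be a pro-$p$ group, with $p$ odd, so that any solution is a totally real field. The answer is then yes when $G$ is finite, by the theorem of Scholz and Reichardt \cite[Ch.~2]{Ser92}, and no when $G = \Z_p^2$.

Many Galois representations with large image have been constructed by group-theoretic and cohomological methods, following Greenberg \cite{Gre16} (see e.g.\ \cite{Mai23, Ray26}), but their images are not pro-$p$. For odd $p$, Lim and Maire \cite{Lim26} obtain representations with open image in $\GL_n(\Z_p)$ in which the trace of complex conjugation has any possible absolute value other than $n$. Ramakrishna \cite{Ram98} constructed an even representation with large image by deforming a mod $3$ representation. His method has been greatly extended in \cite{Fak21, Fak22}, for $p$ large, but these results do not prescribe the image as an abstract group. The work closest to ours is that of Hajir, Larsen, Maire and Ramakrishna \cite{Haj24}. They bring out the role of the elements that are conjugate to powers of themselves, and they realize every `stably inertially generated' pro-$p$ group, such as a principal congruence subgroup of $\SL_n(\Z_p)$, by a tamely ramified extension. Their construction has infinitely many steps and allows new ramified primes at each one.

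We give a necessary and sufficient condition when the Lie algebra $\fg$ of $G$ is reductive. Call $\tau \in G$ \emph{tame} if $\log \tau$ is a nilpotent element of $[\fg, \fg]$, and let $G^t$ be the closed normal subgroup generated by the tame elements. Write $\fg = \fs \oplus \fa$, where $\fs$ is the ideal spanned by the nilpotent elements of $[\fg, \fg]$, and $\fa$ is the sum of the centre and the anisotropic simple factors.
\begin{introthm}\label{introthm_main}
Let $p$ be an odd prime, and let $G$ be a $p$-adic analytic pro-$p$ group with reductive Lie algebra, whose image in $\GL(\fa)$ is torsion-free. Then the following are equivalent:
\begin{enumerate}
\item $G$ is the Galois group of an extension of $\Q$.
\item $G$ is the Galois group of an extension of $\Q$ that is ramified at only finitely many primes.
\item $G / G^t$ is procyclic.
\end{enumerate}
If $G = G^t$, then $G$ is the Galois group of a finitely ramified extension of every number field.
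\end{introthm}
The hypothesis on torsion is automatic if $\dim \fa < p-1$. Thus it holds for every finite $p$-group, for every open pro-$p$ subgroup of $\SL_n(\Q_p)$ or $\GL_n(\Q_p)$, and for every $G$ when $p > \dim G + 1$. It also holds when $G$ is uniform. We prove nothing when it fails, when $p = 2$, or when $\fg$ is not reductive.

The following special case supplies the value of the trace that is missing from \cite{Lim26}. It also shows that the answer to Problem \ref{problem} is not determined by the Lie algebra.
\begin{introthm}\label{introthm_GLn}
Let $p$ be an odd prime, and let $n \geq 2$, $k \geq 1$.
\begin{enumerate}
\item The principal congruence subgroups of level $p^k$ of $\SL_n(\Z_p)$ and of $\GL_n(\Z_p)$ are Galois groups of finitely ramified extensions of $\Q$. In particular, there is a finitely ramified representation $G_\Q \to \GL_n(\Z_p)$ with open image that is trivial on complex conjugation.
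\item The group of matrices in $\SL_n(\Z_p)$ that are trivial modulo $p$ and diagonal modulo $p^2$ is a Galois group over $\Q$ if and only if $n = 2$.
\end{enumerate}
\end{introthm}

The substance of Theorem \ref{introthm_main} is the implication (3) $\Rightarrow$ (2), and its proof has two parts. One is a lifting theorem, Theorem \ref{thm_lifting}. It says that if a deep enough finite quotient of $G$ has been realized with suitable local behaviour, then a small perturbation of this realization lifts to $G$. We first add primes so as to bound the exponent of a Selmer group, and then solve the defining relations of the Galois group by Hensel's lemma. What matters is that the required depth depends on $G$ and a choice of generators, and not on the number of ramified primes, which grows with the depth. Working modulo a power of $p$ determined by the image is the principle of the relative deformation theory of \cite{Fak21}. The technique of feeding such a uniform bound into Hensel's lemma is used by Thorne \cite{Tho26} to prove modularity.

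The other part, Theorem \ref{thm_finite}, provides the finite realizations. It is a version of the Scholz--Reichardt theorem in which every inertia group away from $p$ is generated by a conjugate of one of a given list of generators. The usual proof does not give this, because its auxiliary primes have central inertia, and central elements of a quotient of $G$ need not lift to tame elements. We argue by induction on the nilpotency class. The abelian case uses the doubling argument of Khare, Larsen and Ramakrishna \cite{Kha05}. In the inductive step we make many attempts at once, indexed by a grid, and show by counting that one of them succeeds. This is related to Shafarevich's device of solving a larger problem and passing to a quotient \cite[Ch.~IX, \S 6]{Neu08}, and to Smith's use of product sets of primes \cite{Smi17}.

\subsection{Notation}\label{subsec_notation}

The prime $p$ is odd throughout. Homomorphisms and cocycles are continuous, and generation is meant topologically. We write $G_K$ for the absolute Galois group of a number field $K \subset \overline{\Q}$, and $D_v \leq G_\Q$ for a decomposition group at the prime $v$. If $\Sigma$ is a finite set of primes, then $\Q_\Sigma$ is the maximal extension of $\Q$ unramified outside $\Sigma \cup \{\infty\}$. The infinite place plays no role, as $p$ is odd. We fix a surjection $\chi : G_\Q \to \Z_p$ that is unramified outside $p$.

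A \emph{marked prime} is a prime $q \equiv 1 \bmod p$, together with a choice of $D_q$ and of elements $x_q, y_q \in D_q$. Here $x_q$ lies in the inertia group and generates its maximal pro-$p$ quotient, and $y_q$ is an arithmetic Frobenius lift. The maximal pro-$p$ quotient of $D_q$ is generated by $x_q$, $y_q$, subject to the single relation $y_q x_q y_q^{-1} = x_q^q$. A homomorphism $\psi : G_\Q \to P$ has \emph{type} $(x, y)$ at $q$ if the pair $(\psi(x_q), \psi(y_q))$ is conjugate in $P$ to $(x, y)$.

A \emph{$p$-module} is a finite abelian $p$-group $M$ on which $G_\Q$ acts through a finite $p$-group. A \emph{splitting field} for $M$ is a field $K = L(\mu_{p^n})$, where $n \geq 1$, $p^n M = 0$, and $L / \Q$ is a finite Galois $p$-extension such that $G_L$ acts trivially on $M$. We set $M^\ast = \Hom(M, \mu_{p^n})$.

We will often use the following consequence of the Burnside basis theorem. Let $N$ be the closed normal closure of a subset $Y$ of a pro-$p$ group $P$. Then a closed subgroup that surjects onto $P / N$, and contains a conjugate of each element of $Y$, is equal to $P$.

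\section{Galois cohomology}\label{sec_cohomology}

This section contains the arithmetic input to the paper. In \S\ref{subsec_duality} we record some consequences of Poitou--Tate duality \cite[Ch.~VIII, \S 6]{Neu08}. In \S\ref{subsec_linking} we show how to choose several primes, and a cohomology class ramified at each, so that the value of each class at the Frobenius of every other prime is prescribed.

\subsection{Consequences of duality}\label{subsec_duality}

If $K$ is a splitting field, then $\Gal(K / \Q)$ is the product of a $p$-group and a group $\Delta \cong \Gal(\Q(\mu_p) / \Q)$. The group $\Delta$ acts trivially on $M$, and it acts on $M^\ast$ by the Teichm\"uller character $\omega \neq 1$.
\begin{lemma}\label{lem_restriction}
Let $M$ be a $p$-module with splitting field $K$. Then the maps $H^1(\Q, M^\ast) \to \Hom(G_K, M^\ast)$ and $H^2(\Q, M) \to \prod_v H^2(\Q_v, M)$ are injective.
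\end{lemma}
\begin{proof}
The normal subgroup $\Delta$ has order prime to $p$ and no invariants in $M^\ast$, so $H^1(K / \Q, M^\ast) = 0$. This proves the first statement. By the Chebotarev density theorem, an everywhere locally trivial class in $H^1(\Q, M^\ast)$ is therefore zero, and the second statement follows by duality.
\end{proof}
\begin{lemma}\label{lem_embedding}
Let $A$ be a $p$-module with splitting field $K$, and let $\Sigma$ be a finite set containing the primes ramified in $K$. There is a finite set $T$ of primes, split in $K$ and disjoint from $\Sigma$, with the following property. Suppose given:
\begin{enumerate}
\item An extension $1 \to A^r \to P \to \overline{P} \to 1$ of finite $p$-groups, for some $r \geq 1$.
\item A homomorphism $\overline{\psi} : G_\Q \to \overline{P}$, inducing the given action on $A^r$, and unramified outside a finite set $\Sigma \sqcup T \sqcup B$.
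\item For each $v \in \Sigma \cup T \cup B$, a lift $\psi_v : D_v \to P$ of $\overline{\psi}|_{D_v}$.
\end{enumerate}
Then $\overline{\psi}$ has a lift $\psi : G_\Q \to P$, unramified outside $\Sigma \cup T \cup B$, such that $\psi|_{D_v}$ is conjugate to $\psi_v$ for $v \in \Sigma$, and $\psi$ agrees with $\psi_v$ on inertia for $v \in B$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem_restriction} and Chebotarev, we can choose $T$ so that the finite group $H^1(\Q_\Sigma / \Q, A^\ast)$ injects into $\oplus_{t \in T} H^1(\Q_t, A^\ast)$. By duality, the map
\[ H^1(\Q, A) \to \bigoplus_{v \in \Sigma} H^1(\Q_v, A) \oplus \bigoplus_{v \notin \Sigma \cup T} H^1(\Q_v, A) / H^1_{ur}(\Q_v, A) \]
is surjective, and the same is true for $A^r$. At each prime outside $\Sigma \cup T \cup B$, choose an unramified lift $\psi_v$. As $\overline{\psi}$ lifts everywhere locally, Lemma \ref{lem_restriction} shows that it lifts globally. The global lift differs from each $\psi_v$ by a local cocycle, almost always unramified, and we correct it using the displayed surjection.
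\end{proof}
Let $Q$ be a finite set of marked primes, and let $\Pi_Q$ be the maximal pro-$p$ quotient of $\Gal(\Q_{Q \cup \{p\}} / \Q)$. Fix an element $x_0$ of an inertia group at $p$ with $\chi(x_0) = 1$. Let $F_Q$ be the free pro-$p$ group on the symbols $x_0$ and $x_q$ ($q \in Q$). The following presentation is well known (see \cite[\S 11]{Koc02}).
\begin{lemma}\label{lem_Koch}
The map $F_Q \to \Pi_Q$ is surjective. If we also write $y_q$ for any element of $F_Q$ mapping to $y_q$, then its kernel is normally generated by the elements $y_q x_q y_q^{-1} x_q^{-q}$ $(q \in Q)$.
\end{lemma}
\begin{proof}
By the Kronecker--Weber theorem, the map is an isomorphism on Frattini quotients. If the relations did not suffice, the group that they define would have a quotient $\Pi'$ which is a central extension of $\Pi_Q$ by $\Z / p\Z$, necessarily non-split. The map $G_\Q \to \Pi_Q$ lifts to $\Pi'$ locally at $Q$ (by the relations), at $p$ (as $H^2(\Q_p, \F_p) = 0$), and at the unramified primes. By Lemma \ref{lem_restriction} it lifts globally. After twisting by a Dirichlet character, the lift is unramified outside $Q \cup \{p\}$. It then splits the extension, a contradiction.
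\end{proof}

\subsection{Linking primes}\label{subsec_linking}

In the next proposition, we cannot choose the value of a class at the Frobenius of its own prime. The point is that we can know this value before choosing all the others. The argument is a version of the one in \cite{Kha05}.
\begin{proposition}\label{prop_linking}
Let $M$ be a $p$-module, generated as a $G_\Q$-module by an element $e$. Let $K$ be a splitting field, let $\Sigma$ be a finite set containing the primes ramified in $K$, and let $L' / \Q$ be a finite Galois $p$-extension. For $j = 1, \dots, b$, suppose given $g_j \in G_K$ and classes $\xi_{j, v} \in H^1(\Q_v, M)$ $(v \in \Sigma)$.

Then there exist $s_1, \dots, s_b \in M$ with the following property. For any matrix $(m_{ij})$ of elements of $M$ with $m_{jj} = s_j$, there are distinct marked primes $q_1, \dots, q_b \notin \Sigma$ and classes $\xi_1, \dots, \xi_b \in H^1(\Q, M)$ such that:
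\begin{enumerate}
\item $q_j$ splits in $K$ and is unramified in $L'$, and $y_{q_j}|_{L'} = g_j|_{L'}$.
\item $\xi_j$ is unramified outside $\Sigma \cup \{q_j\}$, and restricts to $\xi_{j, v}$ at each $v \in \Sigma$.
\item $\xi_j(x_{q_j}) = e$, and $\xi_j(y_{q_i}) = m_{ij}$ for all $i, j$.
\end{enumerate}
\end{proposition}
\begin{proof}
Enlarge $\Sigma$, taking the new local classes to be zero, so that it contains the primes ramified in $L'$, and so that the primes above it generate the class group of $K$. Write $K = L(\mu_{p^n})$, and identify $\mu_{p^n}$ with $p^{-n}\Z / \Z$. We consider primes $\fq$ of $K$ lying above completely split primes $q \notin \Sigma$. For each one, mark $q$ by elements $x_\fq, y_\fq$ of a decomposition group above $\fq$. We normalize $x_\fq$ so that the local pairing of a class $\xi$ with an unramified class $\eta$ is $\langle \xi(x_\fq), \eta(y_\fq) \rangle$.

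For a finite set $\Sigma' \supset \Sigma$, define
\[ \theta_{\Sigma'} : G_K \to \Hom( H^1(\Q_{\Sigma'} / \Q, M^\ast), \Q / \Z), \qquad \theta_{\Sigma'}(g)(\eta) = \langle e, \eta(g) \rangle. \]
This homomorphism is surjective. Indeed, $\eta(G_K)$ is a submodule of $M^\ast$, so if it is orthogonal to $e$ then it is zero, and then $\eta = 0$ by Lemma \ref{lem_restriction}. Suppose given local classes $\xi_v$ ($v \in \Sigma'$), and let $q \notin \Sigma'$. By duality, there is a global class $\xi$ with these restrictions, unramified outside $\Sigma' \cup \{q\}$ and with $\xi(x_\fq) = e$, if and only if
\begin{equation}\label{eqn_governing}
\theta_{\Sigma'}(y_\fq)(\eta) = - \sum_{v \in \Sigma'} \inv_v(\xi_v \cup \eta) \quad \text{for all } \eta.
\end{equation}
This Chebotarev condition has positive density, independent of the $\xi_v$. It is a condition in the abelian extension of $K$ cut out by the classes $\eta$, on whose Galois group $\Delta$ acts by $\omega$. That extension is linearly disjoint over $K$ from $L''K$, for any Galois $p$-extension $L'' / \Q$.

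It follows that the set $\cP_j$ of primes $\fq$ satisfying the next two conditions has positive density:
\begin{itemize}
\item There is a class $\xi_{j, \fq}$ satisfying (2), with $\xi_{j, \fq}(x_\fq) = e$.
\item $y_\fq$ is conjugate to $g_j$ in $\Gal(L'K / K)$.
\end{itemize}
We can conjugate the marking by $G_K$ to obtain (1), without changing the values of any class. The restriction of $\xi_{j, \fq}$ to $G_K$ is uniquely determined, by our assumption on the class group. Choose $s_j$ so that $\xi_{j, \fq}(y_\fq) = s_j$ for all $\fq$ in a subset $\cP'_j \subset \cP_j$ of positive upper density.

Fix $i \neq j$, and primes $\fq_1, \dots, \fq_r \in \cP_i$ of distinct residue characteristics. We claim that, as $\fq$ varies in $\cP_j$, the tuple
\[ \big( \xi_{i, \fq_\nu}(y_\fq), \, \xi_{j, \fq}(y_{\fq_\nu}) \big)_{1 \leq \nu \leq r} \]
is equidistributed in $(M \times M)^r$. The first coordinates are given by Frobenius in the Galois $p$-extension of $\Q$ cut out by the $\xi_{i, \fq_\nu}$. The map $G_{L'K} \to M^r$ defined by these classes is surjective, because the inertia groups at the conjugates of $\fq_\nu$ generate the $\nu$th factor. Prescribing the second coordinates, together with the existence of $\xi_{j, \fq}$, is a condition of the form (\ref{eqn_governing}), where $\Sigma'$ is obtained from $\Sigma$ by adding the primes below the $\fq_\nu$. The claim follows from the linear disjointness noted above.

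Now let $\mathcal{B} \subset \cP_j$ have positive upper density. Then for all but finitely many $\fq' \in \cP_i$, the set
\[ \{ \fq \in \mathcal{B} : \xi_{i, \fq'}(y_\fq) = m_{ji}, \ \xi_{j, \fq}(y_{\fq'}) = m_{ij} \} \]
has positive upper density. Otherwise the claim would bound the upper density of $\mathcal{B}$ by $(1 - |M|^{-2})^r$ for every $r$. We can therefore choose the first prime in $\cP'_1$ so that each of $\cP'_2, \dots, \cP'_b$ still has positive upper density after these conditions have been imposed on it. We choose the second prime in the same way from what remains of $\cP'_2$, and so on.
\end{proof}

\section{Finite $p$-groups}\label{sec_finite}

We prove here the following refinement of the Scholz--Reichardt theorem.
\begin{theorem}\label{thm_finite}
Let $P$ be a finite $p$-group, generated by elements $g_0, \tau_1, \dots, \tau_d$. Let $n \geq 1$, and let $\Sigma$ be a finite set of primes. Then there is a surjection $\rho : G_\Q \to P$, and a finite set $Q = Q_1 \sqcup \dots \sqcup Q_d$ of marked primes disjoint from $\Sigma$, such that:
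\begin{enumerate}
\item $\rho$ is unramified outside $Q \cup \{p\}$, and $q \equiv 1 \bmod p^n$ for each $q \in Q$.
\item Each $Q_a$ is non-empty, and $\rho$ has type $(\tau_a, 1)$ at each prime of $Q_a$.
\item $\rho$ is congruent to $g_0^\chi$ modulo the normal closure of $\tau_1, \dots, \tau_d$.
\end{enumerate}
\end{theorem}
We add the generators one at a time, using the next proposition. For the induction it is essential that the number of new primes depends only on the nilpotency class.
\begin{proposition}\label{prop_adjoin}
Let $c, n \geq 1$, and let $b = 2 \cdot 3^{c-1}$. Let $P = N \rtimes H$ be a finite $p$-group, where $N$ has class at most $c$ and is the normal closure in $P$ of an element $f$. Suppose given:
\begin{enumerate}
\item A surjection $\varphi : G_\Q \to H$, unramified outside a finite set $\Sigma \ni p$.
\item For each $v \in \Sigma$, a homomorphism $\psi_v : D_v \to P$ whose projection to $H$ is conjugate to $\varphi|_{D_v}$.
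\item Elements $z_1, \dots, z_b$ of the centre of $N$.
\end{enumerate}
Then there are distinct marked primes $q_1, \dots, q_b \notin \Sigma$, congruent to $1$ modulo $p^n$, and a lift $\psi : G_\Q \to P$ of $\varphi$ with the following properties. It is unramified outside $\Sigma \cup \{q_1, \dots, q_b\}$; its restriction to $D_v$ is conjugate to $\psi_v$ for each $v \in \Sigma$; and it has type $(f, z_a)$ at $q_a$.
\end{proposition}
Such a lift is automatically surjective. We will use the proposition in the following way. Let $\varphi$ be a homomorphism from $G_\Q$ to a finite $p$-group $P_1$, with image $H$, and let $f \in P_1$ have normal closure of class at most $c$. Let $N$ be the subgroup generated by the $H$-conjugates of $f$. Apply the proposition with $\psi_v = \varphi|_{D_v}$ and $z_a = 1$, and compose with the multiplication map $N \rtimes H \to P_1$. The result has image $\langle H, f \rangle$, is congruent to $\varphi$ modulo the normal closure of $f$, is conjugate to $\varphi$ on $D_v$ for $v \in \Sigma$, and has type $(f, 1)$ at $b$ new primes. We call this \emph{adjoining} $f$.
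\begin{lemma}\label{lem_grid}
Let $D$ be a non-empty finite set. There is a non-empty finite set $I$, and functions $\alpha, \alpha' : I \times I \to D$, with the following property: for any functions $u, u' : I \to D$, there is a pair $(i, j)$ with $\alpha(i, j) = u(i)$ and $\alpha'(i, j) = u'(j)$.
\end{lemma}
\begin{proof}
If $\alpha, \alpha'$ are chosen uniformly at random, then the probability of failure is at most $|D|^{2|I|} (1 - |D|^{-2})^{|I|^2}$. This is less than 1 when $I$ is large.
\end{proof}
\begin{proof}[Proof of Proposition \ref{prop_adjoin}]
We may increase $n$ so that $p^n$ is a multiple of $|P|$. After conjugation, we can write $\psi_v = \xi_v \varphi|_{D_v}$ for a cocycle $\xi_v : D_v \to N$. Let $K$ be obtained by adjoining $\mu_{p^n}$ to the field cut out by $\varphi$.

Suppose first that $c = 1$. Apply Proposition \ref{prop_linking} with $M = N$, $e = f$, $b = 2$, $L' = \Q$, $\xi_{1, v} = \xi_v$ and $\xi_{2, v} = 0$. Take $m_{12} = z_1 - s_1$ and $m_{21} = z_2 - s_2$. Then $\psi = (\xi_1 + \xi_2) \varphi$ has the required properties.

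Now let $c \geq 2$, and assume the result for $c - 1$. Set $b' = b / 3$. Let $A$ be the $c$th term of the lower central series of $N$. It is central in $N$, so it is a $p$-module via $\varphi$. Let $T$ be the set attached to $(A, K, \Sigma)$ by Lemma \ref{lem_embedding}, and mark its elements. Apply Lemma \ref{lem_grid} to $D = A^{b'}$, to obtain $I$ and functions $\alpha = (\alpha_a)_a$, $\alpha' = (\alpha'_a)_a$. Set
\[ J = I \times A^T \times A^{b'}, \qquad \Omega = I \times J, \]
and write elements of $J$ as $j = (\bar{\jmath}, (j_t)_t, (j_a)_a)$.

Let $f_i \in N^\Omega$ be the function equal to $f$ on the row $\{i\} \times J$ and to 1 elsewhere. Define $f'_j$ in the same way using the column $I \times \{j\}$. Let $H_\Omega$ be the subgroup of $N^\Omega \rtimes H$ generated by $H$ and the elements $f_i$, $f'_j$. As $N$ is generated by the $H$-conjugates of $f$, the group $H_\Omega$ contains every function that is constant on one row or column and trivial elsewhere. It therefore contains the constant functions, and we regard $P$ as a subgroup of $H_\Omega$ in this way. Taking commutators of rows with columns shows that it also contains $[N, N]^\Omega \supset A^\Omega$.

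\emph{Step 1: rows and columns.} In $H_\Omega / A^\Omega$, the normal closures of the $f_i$ and $f'_j$ have class at most $c - 1$. Starting from $\varphi$, adjoin these elements in turn, each time preserving the local behaviour at $\Sigma \cup T$ and at the primes already added. This introduces disjoint sets $B_i$, $B'_j$ of $b'$ marked primes each. By Lemma \ref{lem_embedding}, the result lifts to a homomorphism $\psi^0 : G_\Q \to H_\Omega$, ramified at no further primes, with the following properties:
\begin{itemize}
\item If $v \in \Sigma$, then $\psi^0|_{D_v}$ is conjugate to $\varphi|_{D_v}$.
\item If $t \in T$, then $d_t = \psi^0(x_t)$ and $\psi^0(y_t)$ lie in $A^\Omega$.
\item $\psi^0$ has type $(f_i, d_q)$ at $q \in B_i$, and type $(f'_j, d_q)$ at $q \in B'_j$, for some $d_q \in A^\Omega$.
\end{itemize}
It lifts $\varphi$ and is surjective. We may assume that each $d_t$ is a constant function. To arrange this, carry out the construction with a much larger grid. By Ramsey's theorem for bipartite graphs, the $A^T$-valued function $(d_t)_t$ is constant on a subgrid of size $|I| \times |J|$. Now restrict all functions to this subgrid. The primes attached to the other rows and columns become unramified.

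\emph{Step 2: the constant function.} Let $N'$ be the normal closure in $H_\Omega$ of the constant function $f$. It contains $N$ and the commutators of $N$ with rows and columns, hence every $A$-valued function that depends on only one of the two variables. It is contained in $N \cdot [N, N]^\Omega$. A $c$-fold commutator in $N$ depends only on the classes of its entries modulo $[N, N]$. The $c$th term of the lower central series of $N'$ is therefore the group $A$ of constant functions, and $N' / A$ has class at most $c - 1$.

Define $A$-valued functions of one variable as follows. For $t \in T$ and $1 \leq a \leq b'$, set $e_t(j) = j_t$ and $e_a(j) = j_a$. Set
\begin{align*}
e_q(j) &= \alpha_a(i, \bar{\jmath}) \, d_q(i, j)^{-1} && \text{if $q$ is the $a$th prime of $B_i$}, \\
e_q(i) &= \alpha'_a(i, \bar{\jmath}) \, d_q(i, j)^{-1} && \text{if $q$ is the $a$th prime of $B'_j$}.
\end{align*}
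These functions lie in $N'$ and are central in $N^\Omega$. We can thus define local homomorphisms to $N' \rtimes H_\Omega$ by taking $(\xi_v, \varphi|_{D_v})$ at $v \in \Sigma$, and
\begin{align*}
x_t &\mapsto (e_t, d_t), & y_t &\mapsto (1, \psi^0(y_t)) && (t \in T), \\
x_q &\mapsto (1, f_i), & y_q &\mapsto (z_a e_q, d_q) && (q \text{ the $a$th prime of } B_i), \\
x_q &\mapsto (1, f'_j), & y_q &\mapsto (z_{b'+a} e_q, d_q) && (q \text{ the $a$th prime of } B'_j).
\end{align*}
Apply the inductive hypothesis to the group $(N' / A) \rtimes H_\Omega$, the surjection $\psi^0$, the images of these local homomorphisms, and the central elements $z_{2b'+a} e_a$. This introduces one more set $B''$ of $b'$ primes. Lift the result to $N' \rtimes H_\Omega$ using Lemma \ref{lem_embedding}, and compose with the multiplication map to $H_\Omega$. We obtain a lift $\Psi : G_\Q \to H_\Omega$ of $\varphi$, and \emph{constants} $u_t, u_q, u_a \in A$, such that:
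\begin{itemize}
\item If $v \in \Sigma$, then $\Psi|_{D_v}$ is conjugate to $\psi_v$.
\item If $t \in T$, then $\Psi(x_t)$ is conjugate to $u_t e_t d_t$.
\item $\Psi$ has type $(f_i, z_a u_q e_q d_q)$ at the $a$th prime $q$ of $B_i$.
\item $\Psi$ has type $(f'_j, z_{b'+a} u_q e_q d_q)$ at the $a$th prime $q$ of $B'_j$.
\item $\Psi$ has type $(f, z_{2b'+a} u_a e_a)$ at the $a$th prime of $B''$.
\item $\Psi$ is unramified at all other primes.
\end{itemize}

\emph{Step 3: choice of a point of the grid.} Evaluation at $(i, j) \in \Omega$ gives a homomorphism $H_\Omega \to P$. Let $\psi$ be its composite with $\Psi$. It is unramified outside $\Sigma \cup T \cup B_i \cup B'_j \cup B''$. Take $j_t = (u_t d_t)^{-1}$ and $j_a = u_a^{-1}$. Then $\psi$ is unramified at $T$ and has the required types at $B''$. It remains to choose $(i, \bar{\jmath}) \in I \times I$. The types at $B_i$ and $B'_j$ are the required ones if
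\[ \alpha(i, \bar{\jmath}) = (u_q^{-1})_{q \in B_i} \quad \text{and} \quad \alpha'(i, \bar{\jmath}) = (u_q^{-1})_{q \in B'_j}. \]
The right-hand sides depend only on $i$ and only on $\bar{\jmath}$, respectively, so Lemma \ref{lem_grid} provides a solution. We take $q_1, \dots, q_b$ to be the elements of $B_i \cup B'_j \cup B''$.
\end{proof}
\begin{proof}[Proof of Theorem \ref{thm_finite}]
Start with $g_0^\chi$, and adjoin $\tau_1, \dots, \tau_d$ in turn. At each step, preserve the local behaviour at $\Sigma \cup \{p\}$ and at the primes already added.
\end{proof}

\section{Lifting}\label{sec_lifting}

Throughout this section, $G$ is a $p$-adic analytic pro-$p$ group whose Lie algebra $\fg \neq 0$ is semisimple with no anisotropic factor, and $\tau_1, \dots, \tau_d \in G$ are tame elements.

The $G$-submodules of $\fg$ are ideals, so $\fg$ is a semisimple $G$-module. The algebra $E = \End_G(\fg)$ is contained in the centroid of $\fg$, so it is a product of fields. Let $\cO$ be its maximal order. We fix the following data:
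\begin{itemize}
\item A lattice $\Lambda \subset \fg$, stable under $G$ and $\cO$, with $[\Lambda, \Lambda] \subset p \Lambda$. We take it small enough that $\exp$ identifies $\Lambda$, with its Campbell--Hausdorff group law \cite[Ch.~9]{Dix99}, with an open normal subgroup of $G$.
\item A nilpotent element $X \in \Lambda$ with non-zero component in each simple factor.
\end{itemize}
Let $U_k = \exp(p^k \Lambda)$. This group acts trivially on $\Lambda / p^k \Lambda$, and $U_k / U_{k+m} \cong \Lambda / p^m \Lambda$ if $k \geq m$. Let $\cA$ be the $\Z_p$-span of $\Ad(G)$. By the double centralizer theorem, it has finite index in $\End_\cO(\Lambda)$.

We will work with an integer $m \geq 1$, and we set $W = \Lambda / p^m \Lambda$. A \emph{constant} is a number that depends only on $G$, $\Lambda$, $X$ and the $\tau_a$. A group is \emph{bounded} if it is killed by $p^C$ for a constant $C$. We always assume that $m$ exceeds a suitable constant.
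\begin{theorem}\label{thm_lifting}
There is a constant $m_0$ with the following property. Let $m \geq m_0$, let $\rho : G_\Q \to G / U_{4m}$ be a surjection, and let $Q = Q_1 \sqcup \dots \sqcup Q_d$ be a finite set of marked primes such that:
\begin{enumerate}
\item $\rho$ is unramified outside $Q \cup \{p\}$.
\item If $q \in Q_a$, then $q \equiv 1 \bmod p^{5m}$ and $\rho$ has type $(\tau_a, 1)$ at $q$.
\end{enumerate}
Then there is a finitely ramified surjection $\widetilde{\rho} : G_\Q \to G$, congruent to $\rho$ modulo $U_{3m}$, such that $\widetilde{\rho}(x_q)$ is conjugate to $\tau_a$ for each $q \in Q_a$.
\end{theorem}
The proof takes up the rest of the section. We begin by solving the local relations.
\begin{lemma}\label{lem_local_lift}
Let $\tau \in G$ be tame. There exists $h \in \fg$ such that, for every $q \in \Z_p$ close enough to $1$, the element $\sigma = \exp(\log(q) h)$ satisfies $\sigma \tau \sigma^{-1} = \tau^q$.
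\end{lemma}
\begin{proof}
Let $Y = \log \tau$. We have $\Ad \tau = s e^{\ad Y}$, where $s$ is an automorphism of finite order fixing $Y$. By the Jacobson--Morozov theorem, there exists $h$ with $[h, Y] = Y$. After averaging, we can assume that $sh = h$. Then $\Ad(\tau^{-1}) h = h + Y$. With $t = \log q$, a calculation in the group of affine transformations of the line gives
\[ \tau^{-1} \sigma \tau \sigma^{-1} = \exp(t(h + Y)) \exp(-th) = \exp((q-1) Y) = \tau^{q-1}. \qedhere \]
\end{proof}
\begin{definition}
An approximation of precision $m$ consists of a finite set $Q$ of marked primes $q \equiv 1 \bmod p^{5m}$, a surjection $\rho : \Pi_Q \to G / U_{4m}$, and elements
\[ \tau_q \in \{ \tau_1, \dots, \tau_d, \exp(p^{3m} X) \} \qquad (q \in Q), \]
such that $\rho(x_q) = \tau_q U_{4m}$ and $\rho(y_q) = 1$.
\end{definition}
We say that $q$ is of the \emph{first kind} if $\tau_q$ is one of the $\tau_a$, and then we set $\delta_q = 1 - \Ad \tau_q$. Otherwise $q$ is of the \emph{second kind}, and we set $\delta_q = - \ad X$. Let $\fz_q$ be the kernel of $\delta_q$ on $\Lambda$. It is an $\cO$-module direct summand, and $\exp(\fz_q)$ commutes with $\tau_q$. Let $\overline{\fz}_q$ be its image in $W$. We define $\Sel(\rho) \subset H^1(\Pi_Q, W)$ by the conditions
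\begin{equation}\label{eqn_local_conditions}
f(x_q) \in \delta_q W, \qquad f(y_q) \in \overline{\fz}_q \qquad (q \in Q).
\end{equation}
These depend only on the class of $f|_{D_q}$. They are unchanged if the marking at $q$ is conjugated by an element that acts trivially on $W$.

Any cocycle $f : F_Q \to W$ such that $f(y_q) \in \overline{\fz}_q$ for all $q$ factors through $\Pi_Q$. Indeed, in $W \rtimes G / U_{4m}$ the images of $x_q$ and $y_q$ commute, and the image of $x_q$ has order dividing $p^{5m}$, so Lemma \ref{lem_Koch} applies.

We use Hensel's lemma in the following form.
\begin{lemma}\label{lem_Hensel}
Let $\Phi \in \Z_p[[t_1, \dots, t_s]]^r$, and let $J : \Z_p^s \to \Z_p^r$ be its linear part. Suppose that $p^C$ kills the cokernel of $J$, and that $\Phi(0) \equiv 0 \bmod p^{2C+1}$. Then $\Phi$ has a zero in $(p\Z_p)^s$.
\end{lemma}
\begin{proof}
Choose an integral matrix $J'$ with $JJ' = p^C$. Then $p^{-2C} \Phi(p^C J' z) = c + z + R(z)$, where $c \equiv 0 \bmod p$ and $R$ is an integral series with no terms of degree less than 2. The map $z \mapsto -c - R(z)$ is a contraction of $(p\Z_p)^r$, so it has a fixed point.
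\end{proof}
\begin{proposition}\label{prop_Hensel}
For each $C \geq 0$, the following holds as soon as $m$ exceeds $2C$ by a suitable constant. If $\rho$ is an approximation of precision $m$ with $p^C \Sel(\rho) = 0$, then there is a homomorphism $\widetilde{\rho} : \Pi_Q \to G$, congruent to $\rho$ modulo $U_{3m}$, such that each $\widetilde{\rho}(x_q)$ is conjugate to $\tau_q$.
\end{proposition}
\begin{proof}
Write $\varepsilon = p^{3m}$. For each $q \in Q$ there exists $\sigma_q \in U_{4m}$ with $\sigma_q \tau_q \sigma_q^{-1} = \tau_q^q$. For primes of the first kind this follows from Lemma \ref{lem_local_lift}. For primes of the second kind we take $\sigma_q = \exp(\log(q) h)$, for a fixed $h$ with $[h, X] = X$.

Choose a complement $\mathfrak{c}_q$ to $\fz_q$ in $\Lambda$, and a lift $g \in G$ of $\rho(x_0)$. Let $V = \Lambda \oplus \bigoplus_q \mathfrak{c}_q$. For $A = (A_0, (A_q)_q) \in V$, set $g_q = \exp(\varepsilon A_q)$ if $q$ is of the first kind, and $g_q = \exp(A_q)$ if it is of the second kind. Define $\rho_A : F_Q \to G$ by
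\[ \rho_A(x_0) = \exp(\varepsilon A_0) g, \qquad \rho_A(x_q) = g_q \tau_q g_q^{-1}. \]
Then $\rho_0$ lifts $\rho$, and $\rho_A \equiv \rho_0$ modulo $U_{3m}$. Define
\[ \Phi_q(A) = \varepsilon^{-1} \log \big( \sigma_q^{-1} g_q^{-1} \rho_A(y_q) g_q \big) \in \Lambda / \fz_q. \]
If $\Phi_q(A) = 0$, then $g_q^{-1} \rho_A(y_q) g_q \in \sigma_q \exp(\fz_q)$, so $\rho_A$ kills the relation at $q$. By Lemma \ref{lem_Koch}, it is enough to find a zero of $\Phi = (\Phi_q)_q$.

Let $R$ be the ring of formal power series over $\Z_p$ in coordinates on $V$. The Campbell--Hausdorff formula makes $\Lambda \otimes R$ into a pro-$p$ group, and the formulae for $\rho_A$ define a homomorphism $F_Q \to (\varepsilon \Lambda \otimes R) \rtimes G$. Thus
\[ \rho_A(w) = \exp(\varepsilon u_w(A)) \rho_0(w) \qquad (w \in F_Q, \ A \in pV), \]
where $u_w \in \Lambda \otimes R$ has no constant term, and $\Phi$ is given by integral power series. We have $\Phi(0) \equiv 0 \bmod p^m$, because $\sigma_q$ and $\rho_0(y_q)$ lie in $U_{4m}$.

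Modulo $p^m$, the map $w \mapsto u_w$ is a cocycle. Its linear part is the cocycle $f_A : F_Q \to W$ with $f_A(x_0) = A_0$ and $f_A(x_q) = \delta_q A_q$. Moreover $\Phi_q \equiv \Ad(g_q)^{-1} u_{y_q}$. The linear part $J$ of $\Phi$ is therefore given modulo $p^m$ by
\[ V / p^m V \to \bigoplus_q W / \overline{\fz}_q, \qquad A \mapsto (f_A(y_q))_q. \]
Let $Z$ be the kernel of this map. If $A \in Z$, then $f_A$ defines a class in $\Sel(\rho)$, so $p^C f_A$ is a coboundary. The group of coboundaries is generated by $\dim \fg$ elements. The kernel of $A \mapsto f_A$ on $V / p^m V$ is killed by $p^{C_1}$ for a constant $C_1$, because the maps $\delta_q$ belong to a fixed finite set. It follows that $p^{C + C_1} Z$ is generated by $\dim \fg$ elements.

The rank of the source of $J$ exceeds that of its target by $\dim \fg$. If $p^{e_1}, \dots, p^{e_r}$ are its elementary divisors (allowing $e_i = \infty$), then
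\[ Z \cong (\Z / p^m \Z)^{\dim \fg} \oplus \bigoplus_i \Z / p^{\min(e_i, m)} \Z. \]
When $m > 2(C + C_1)$, this forces $e_i \leq C + C_1$ for all $i$, and Lemma \ref{lem_Hensel} gives the required zero.
\end{proof}

It remains to bound the Selmer group, which we do by adding primes of the second kind. We need two more lemmas.
\begin{lemma}\label{lem_evaluation}
The group $H^0(G, W)$ is bounded. Let $\rho : G_\Q \to G / U_{4m}$ be a surjection, and let $K_1$ be obtained by adjoining $\mu_{p^{5m}}$ to the field that it cuts out. Then for any finite $\cO$-submodule $\cS \subset H^1(\Q, W)$, the image of the evaluation map $G_{K_1} \to \Hom_\cO(\cS, W)$ is an $\cA$-submodule, and the cokernel is bounded.
\end{lemma}
\begin{proof}
By \cite[Ch.~V, \S 2]{Laz65}, the groups $H^i(G, \Lambda)$ are finitely generated over $\Z_p$, and $H^i(G, \Lambda) \otimes \Q_p = H^i(\fg, \fg)^G$. This vanishes for $i = 0, 1$. The long exact sequence shows that $H^0(G, W)$ and $H^1(G, W)$ are bounded. The group $\Gal(K_1 / \Q)$ is a central extension of $G / U_{4m}$, so inflation-restriction shows that $H^1(K_1 / \Q, W)$ is bounded too.

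The image $\mathcal{I}$ of the evaluation map is a $G$-stable subgroup, hence an $\cA$-submodule. The common kernel $\cS_0 \subset \cS$ of its elements lies in $H^1(K_1 / \Q, W)$, so it is bounded. The elements of $\mathcal{I}$ embed $\cS / \cS_0$ in a sum of copies of $W$, and $W$ is an injective $\cO / p^m \cO$-module. Hence $\End_\cO(W) \cdot \mathcal{I} = \Hom_\cO(\cS / \cS_0, W)$. The result follows because $\cA$ has finite index in $\End_\cO(\Lambda)$.
\end{proof}
Let $\fz$ be the centralizer of $X$ in $\Lambda$, and let $\overline{\fz}$ be its image in $W$. We write $\mathbf{X}$ for a column vector all of whose entries are $X$.
\begin{lemma}\label{lem_block}
There exist constants $b, C_2$, a row vector $\beta \in \cA^b$ with $\beta \mathbf{X} = 0$, and column vectors $\gamma \in \cA^b$, $h \in \Lambda^b$, with the following property. For any $s_1, \dots, s_b \in \cA$ there is a matrix $B \in M_b(\cA)$, with diagonal entries $s_1, \dots, s_b$, such that:
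\begin{enumerate}
\item $B \mathbf{X} + h = 0$.
\item If $w \in W$ and $v \in [X, W]^b$ satisfy $\gamma w + Bv \in \overline{\fz}^{\, b}$, then $p^{C_2} w = 0$. If moreover $p^k \beta v = 0$ for some $k \geq 0$, then $p^{k + C_2} v = 0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $V = [X, \fg]^e$ and $V' = (\fg / \Q_p \fz)^e$. These are isomorphic faithful $E$-modules, and $\mathbf{X} \in V$. If $e \geq 2$ is large enough, we can therefore write
\[ V \cong \fg \oplus V_1, \qquad V' \cong \fg \oplus V_1, \qquad \text{with } \mathbf{X} \in V_1. \]
Let $\beta_0 : V \to \fg$ be the projection, let $\gamma_0 : \fg \to V'$ be the inclusion, and let $\lambda : V \to V'$ be zero on $\fg$ and the identity on $V_1$. Let $\Theta : V \to V'$ be an $E$-linear isomorphism that permutes the $e$ factors cyclically. Since $E$ is a product of fields, these maps are induced by matrices over $\End_E(\fg)$, and we can take the matrix of $\Theta$ to have zero diagonal. After multiplying by a power of $p$, we can assume that the entries lie in $\cA$.

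Set $b = 2e$. Given the $s_a$ and an integer $u$, let $D = \diag(s_1, \dots, s_e) + u \Theta$ and $D' = \diag(s_{e+1}, \dots, s_b)$, and set
\[ B = \begin{pmatrix} D & \lambda - D \\ \lambda - D' & D' \end{pmatrix}, \quad \beta = (\beta_0, 0), \quad \gamma = \begin{pmatrix} \gamma_0 \\ \gamma_0 \end{pmatrix}, \quad h = - \begin{pmatrix} \lambda \mathbf{X} \\ \lambda \mathbf{X} \end{pmatrix}. \]
Then (1) holds. Consider the determinant of $D + D' - \lambda : V \to V'$, with respect to $\Z_p$-bases of $[X, \Lambda]^e$ and $(\Lambda / \fz)^e$. It is an integral polynomial in $u$ of degree $N = \dim V$, whose $N$th finite difference is $N! \det \Theta$. We choose $u \in \{0, \dots, N\}$ so that its value divides $N! \det \Theta$ in $\Z_p$.

Let $w \in \fg$ and $v = (v_1, v_2) \in V^2$, and let $(r_1, r_2) \in (V')^2$ be the image of $\gamma w + Bv$. Then
\[ (D + D' - \lambda)(v_1 - v_2) = r_1 - r_2, \qquad \gamma_0 w + \lambda v_1 = r_2 + D'(v_1 - v_2). \]
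These equations express $v_1 - v_2$, $w$ and the $V_1$-component of $v_1$ as linear functions of $(r_1, r_2)$. The other component of $v_1$ is a linear function of $\beta v$. The denominators of all these linear functions are bounded independently of the $s_a$. We obtain (2) by applying them to lifts of $w$ and $v$ to $\Lambda$ and $[X, \Lambda]^b$.
\end{proof}
\begin{proposition}\label{prop_killing}
Let $(Q, \rho)$ be an approximation of precision $m$, all of whose primes are of the first kind. Then there is an approximation $(Q', \rho')$ of precision $m$ such that:
\begin{enumerate}
\item $Q \subset Q'$. For $q \in Q$, the element $\tau_q$ is unchanged, and the marking is changed only by conjugation.
\item $\rho' \equiv \rho$ modulo $U_{3m}$.
\item $\Sel(\rho')$ is bounded.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $K_1$ be as in Lemma \ref{lem_evaluation}, and define $K \subset K_1$ in the same way using $\rho$ modulo $U_{3m}$.

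\emph{Step 1: a relaxed Selmer group.} By Lemma \ref{lem_restriction} with $M = \F_p$, the primes of $Q$ are independent in $K_1^\times / (K_1^\times)^p$. For each $q \in Q$ we can therefore choose a marked prime $t(q) \notin Q$, split in $K_1$, such that $q$ is the only element of $Q$ that is not a $p$th power modulo $t(q)$. Let $T$ be the set of these primes. Let $\cS \subset H^1(\Pi_{Q \cup T}, W)$ be the $\cO$-submodule defined by the conditions (\ref{eqn_local_conditions}) at $Q$, with no condition at $T$. We claim that there is an $\cO$-linear map $\pi = (\pi_t)_t : \cS \to W^T$ with bounded kernel.

To an element
\[ (w_0, (A_q)_q, (w_t)_t) \in W \oplus \bigoplus_{q \in Q} W / \overline{\fz}_q \oplus W^T \]
we attach the cocycle $f$ of $F_{Q \cup T}$ with $f(x_0) = w_0$, $f(x_q) = \delta_q A_q$ and $f(x_t) = w_t$. Consider the map that sends this element to $(f(y_q))_q \in W^Q$. Its restriction to $W^T$ is bijective. To see this, filter $W$ by $G$-submodules with graded pieces $\F_p$. On each graded piece, the restriction is given by the matrix of exponent sums of the $x_t$ in the $y_q$. Evaluating the order $p$ characters of conductor $t$ on the $y_q$ shows that this matrix is diagonal and invertible modulo $p$.

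It follows that the submodule $Z$ defined by the conditions $f(y_q) \in \overline{\fz}_q$ is the kernel of a surjection onto the projective $\cO / p^m \cO$-module $\bigoplus_q W / \overline{\fz}_q$. Hence $Z \cong W \oplus W^T$. The cocycles attached to $Z$ factor through $\Pi_{Q \cup T}$, because the relations at $T$ hold trivially, and so we have a surjection $Z \to \cS$. Its kernel contains the image of the map
\[ W \to Z, \qquad w \mapsto \big( (1 - \Ad \rho(x_0)) w, (w)_q, 0 \big). \]
The kernel of this last map lies in $H^0(G, W)$, so it is bounded. By the theory of elementary divisors, the cokernel is the sum of $W^T$ and a bounded module. Thus $p^{C_3} \cS$ is a quotient of $W^T$ for some constant $C_3$, and is therefore isomorphic to a submodule of $W^T$. This proves the claim.

After multiplying $\pi$ by a constant power of $p$, we can assume by Lemma \ref{lem_evaluation} that each map $\gamma_a \pi_t$ is given by evaluation at an element of $G_{K_1}$. Here $\gamma_a$ is the $a$th entry of the vector $\gamma$ of Lemma \ref{lem_block}.

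\emph{Step 2: choice of primes.} The closed commutator subgroup of $G$ is open, so it contains $U_{2m}$. We can therefore find $g' \in G_{\Q(\mu_{p^\infty})}$ with $\rho(g') = \exp(p^{2m} h_a)$. Its $p^m$th power lies in $G_K$ and is killed by every cocycle with values in $W$. Multiplying this power by an element of $G_{K_1}$ as in Step 1, we obtain elements $g_{t, a} \in G_K$ ($t \in T$, $1 \leq a \leq b$) such that
\[ \rho(g_{t, a}) = \exp(p^{3m} h_a), \qquad f(g_{t, a}) = \gamma_a \pi_t(f) \quad \text{for all } f \in \cS. \]

Let $G$ act on $M = \cA / p^m \cA$ by left multiplication. Then $M$ is a $p$-module generated by $e = 1$, and $K$ is a splitting field. We apply Proposition \ref{prop_linking} with indices $(t, a)$, with the elements $g_{t, a}$, and with $\Sigma = Q \cup T \cup \{p\}$. We take $L'$ to be the field cut out by $\rho$ and $\cS$. The local class of index $(t, a)$ is the homomorphism $x_t \mapsto \beta_a$, $y_t \mapsto 0$ at $t$, and is zero at the other primes of $\Sigma$.

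The proposition provides diagonal entries $s_{t, a}$, which we lift to $\cA$. For each $t$, Lemma \ref{lem_block} completes them to a matrix $B_t$. We prescribe the block diagonal matrix with blocks $B_t$, and obtain marked primes $(q_{t, a}, x_{t, a}, y_{t, a})$ and cocycles $\xi_{t, a}$. For any $v \in W$, the function $\xi_{t, a} v$ is a cocycle with values in $W$. Define
\[ \rho' = \exp \Big( p^{3m} \sum_{t, a} \xi_{t, a} X \Big) \rho, \qquad Q' = Q \cup \{ q_{t, a} \}_{t, a}. \]

Then $\rho'$ is a homomorphism satisfying (2). It is surjective because $U_{3m}$ lies in the Frattini subgroup of $G$. It is unramified at $T$ because $\beta \mathbf{X} = 0$. At $q \in Q$ it is conjugate to $\rho$ by an element of $U_{3m}$, and we conjugate the marking accordingly; this does not alter the conditions (\ref{eqn_local_conditions}). Finally,
\[ \rho'(x_{t, a}) = \exp(p^{3m} X), \qquad \rho'(y_{t, a}) = \exp \big( p^{3m} (B_t \mathbf{X} + h)_a \big) = 1. \]
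Thus $(Q', \rho')$ is an approximation satisfying (1).

\emph{Step 3: the bound.} Let $f$ be a cocycle representing a class in $\Sel(\rho')$. Set $v_{t, a} = f(x_{t, a}) \in [X, W]$ and $v_t = (v_{t, a})_a$. The cocycle
\[ f^0 = f - \sum_{t, a} \xi_{t, a} v_{t, a} \]
is unramified at the $q_{t, a}$ and has the same local classes as $f$ at $Q$. Its class therefore lies in $\cS$. For each $t \in T$, we have
\[ \gamma \pi_t(f^0) + B_t v_t = (f(y_{t, a}))_a \in \overline{\fz}^{\, b}, \qquad f^0(x_t) = - \beta v_t. \]
Lemma \ref{lem_block} gives $p^{C_2} \pi(f^0) = 0$. Hence $p^{C_4} f^0$ is a coboundary for some constant $C_4$, and in particular $p^{C_4} \beta v_t = 0$. The same lemma now gives $p^{C_2 + C_4} v_t = 0$ for every $t$. Thus $p^{C_2 + C_4} f = p^{C_2 + C_4} f^0$ is a coboundary.
\end{proof}
\begin{proof}[Proof of Theorem \ref{thm_lifting}]
As $\rho$ is surjective, we can conjugate the markings so that $(Q, \rho)$ is an approximation of precision $m$. Apply Proposition \ref{prop_killing} and then Proposition \ref{prop_Hensel}. This is possible once $m$ exceeds a constant. The resulting homomorphism $\Pi_{Q'} \to G$ is surjective modulo $U_{3m}$, and hence surjective.
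\end{proof}

\section{Deduction of Theorems \ref{introthm_main} and \ref{introthm_GLn}}

We can now prove the results announced in the introduction, beginning with Theorem \ref{introthm_main}, whose statement we recall.
\begin{theorem}
Let $G$ be a $p$-adic analytic pro-$p$ group with reductive Lie algebra $\fg = \fs \oplus \fa$, whose image in $\GL(\fa)$ is torsion-free. Then the following are equivalent:
\begin{enumerate}
\item $G$ is the Galois group of an extension of $\Q$.
\item $G$ is the Galois group of an extension of $\Q$ that is ramified at only finitely many primes.
\item $G / G^t$ is procyclic.
\end{enumerate}
If $G = G^t$, then $G$ is the Galois group of a finitely ramified extension of every number field.
\end{theorem}
\begin{proof}
Clearly (2) implies (1). Suppose that (1) holds. The inertia group at a prime $q \neq p$ is generated by an element $\tau$ that is conjugate to $\tau^q$. Then $\log \tau$ is conjugate under $\Ad(G)$ to $q \log \tau$, so its component in $[\fg, \fg]$ is nilpotent. We check that its component in the centre $\mathfrak{c}$ of $\fg$ is zero. The group $G$ acts on $\mathfrak{c}$ through a finite quotient, which cannot have $q$ as an eigenvalue, so this is indeed the case. Thus $\tau$ is tame, and $G / G^t$ is the Galois group of a pro-$p$ extension unramified outside $p$. It is procyclic by Lemma \ref{lem_Koch} with $Q = \emptyset$. This proves (3).

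We next show that $G^t$ has Lie algebra $\fs$. Its Lie algebra contains $\fs$, because the exponentials of small nilpotent elements are tame. Let $S$ be the exponential of a small $G$-stable lattice in $\fs$. It is a closed normal subgroup, and tame elements have finite order in $G / S$. By hypothesis, they lie in the kernel $G_0$ of the adjoint representation of $G / S$. The centre of $G_0$ is open, so its commutator subgroup is finite by Schur's theorem, and its torsion elements form a finite subgroup. Hence $G^t$ has finite image in $G / S$, as required.

Now suppose that (3) holds. Then $\dim \fa \leq 1$, so $\fa$ is the centre of $\fg$. We can choose generators $g_0, \tau_1, \dots, \tau_d$ of $G$ with each $\tau_a$ tame, and with $g_0 = 1$ if $G = G^t$. Let $N$ be the closed normal closure of the $\tau_a$.

Suppose first that $\fa = 0$. Then $N$ is open, since $G / N$ is abelian and $\fg$ is semisimple. Let $\Sigma$ be any finite set of primes. We claim that there is a finitely ramified surjection $\widetilde{\rho} : G_\Q \to G$ with the following properties:
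\begin{itemize}
\item $\widetilde{\rho} \equiv g_0^\chi$ modulo $N$.
\item For each $a$, some element of an inertia group at a prime outside $\Sigma \cup \{p\}$ maps to a conjugate of $\tau_a$.
\end{itemize}
If $G$ is finite, this is Theorem \ref{thm_finite}. Otherwise, choose $m \geq m_0$ with $U_{3m} \subset N$. Apply Theorem \ref{thm_finite} to $G / U_{4m}$ with $n = 5m$, and then apply Theorem \ref{thm_lifting}. This proves the claim, and hence (2).

If $G = G^t$, then $\fa = 0$ and $N = G$. Given a number field $F$, take $\Sigma$ to contain the primes ramified in $F$. Then $G_F$ contains every inertia group at every prime outside $\Sigma$. Thus $\widetilde{\rho}(G_F)$ contains a conjugate of each $\tau_a$, and is equal to $G$. This proves the last assertion of the theorem.

Suppose finally that $\dim \fa = 1$. Then $G / G^t \cong \Z_p$, so $N = G^t$ and $G$ acts trivially on $\fa$. Let $\kappa : G \to \Z_p$ be the surjection with kernel $N$ and $\kappa(g_0) = 1$. Let $Z$ be the exponential of a small lattice in $\fa$. It is central, and $\kappa$ maps it isomorphically onto $p^s \Z_p$ for some $s$. Consequently
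\[ G \cong (G / Z) \times_{\Z / p^s \Z} \Z_p. \]
Apply the claim above to $G / Z$ and the images of our generators. The resulting surjection $\widetilde{\rho}$ satisfies $\kappa \circ \widetilde{\rho} \equiv \chi \bmod p^s$, so $(\widetilde{\rho}, \chi)$ is a finitely ramified homomorphism $G_\Q \to G$. Its image surjects onto $G / N$. It also contains a conjugate of each $\tau_a$, because $\chi$ vanishes on inertia away from $p$. It is therefore equal to $G$.
\end{proof}
\begin{proof}[Proof of Theorem \ref{introthm_GLn}]
Let $\Gamma_k \subset \SL_n(\Z_p)$ be the principal congruence subgroup of level $p^k$. Its Frattini quotient is $\Gamma_k / \Gamma_{k+1} \cong \mathfrak{sl}_n(\F_p)$. This is spanned by the reductions of the integral square-zero matrices $Y = E_{ij}$ and $Y = E_{ii} + E_{ij} - E_{ji} - E_{jj}$ ($i \neq j$). The elements $1 + p^k Y$ are tame, so $\Gamma_k^t = \Gamma_k$. If $G$ is the corresponding subgroup of $\GL_n(\Z_p)$, then $G^t = \Gamma_k$ and $G / G^t \cong 1 + p^k \Z_p$ is procyclic. This proves (1).

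Let $G$ be the group in (2), and let $1 + pY \in G$ be tame. Its logarithm is congruent to $pY$ modulo $p^2$, so $Y$ is both nilpotent and diagonal modulo $p$. Thus $Y \equiv 0 \bmod p$. It follows that $G^t = \Gamma_2$ and $G / G^t \cong (\Z / p\Z)^{n-1}$, which is cyclic only when $n = 2$.
\end{proof}

\end{document}
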